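\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{nota}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prp}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mathscr O}
\newcommand{\Det}{\mathscr D}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\dHilb}{\mathsf{dHilb}}
\newcommand{\Exp}{\mathsf{Exp}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\DR}{\widehat{\mathrm{DR}}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\fib}{fib}
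\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title[The logarithmic degeneration formula for Calabi-Yau $4$-folds]{The logarithmic degeneration formula for Donaldson-Thomas invariants of Calabi-Yau $4$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a degeneration formula for the $\DT_4$-theory of Hilbert schemes of curves along simple normal crossing degenerations of Calabi-Yau $4$-folds, including all projective ones. It expresses the theory of a smooth fibre through the relative logarithmic theories of the components. These are paired by a logarithmic diagonal in the critical cohomology of logarithmic Hilbert schemes of points. This strengthens a theorem of X.~Liu in three ways: the $4$-folds need not be local, no form of Joyce's conjecture is assumed, and the formula splits into independently defined relative theories. The last point answers a question of Liu.
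\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
Virtual classes for moduli of sheaves on Calabi-Yau $4$-folds were constructed by Borisov-Joyce \cite{BJ} and Oh-Thomas \cite{OT1}, after work of Cao-Leung \cite{CL}, and in families by Park \cite{P21,P24}. For $3$-folds, a basic computational tool is the degeneration formula. It is due to Li-Wu \cite{LW} for a smooth double divisor and to Maulik-Ranganathan \cite{MR24,MR25} for simple normal crossing (snc) degenerations. Analogues for local Calabi-Yau $4$-folds were obtained by Cao-Zhao-Zhou \cite{CZZ} and Liu \cite{Liu}, respectively.

Liu's main theorem \cite[Thm.~1.6]{Liu} has three limitations.
\begin{enumerate}
\item The degeneration must be the total space $\Tot(\omega_{\mc Y/\bb A^1})$ over a degeneration of $3$-folds. This supplies orientations and exact Lagrangian structures, but excludes all compact $4$-folds.
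\item It is conditional on a family version of Joyce's conjecture \cite[Conj.~2.6]{Liu}, the required cases of which have been announced by Khan-Kinjo-Park-Safronov.
\item Its component stacks live over the expansions of the whole central fibre. They are not the relative Hilbert stacks of the components, and \cite[Question~1.8]{Liu} asks for a formula in terms of the latter.
\end{enumerate}
We remove all three. We keep Liu's compactifiability hypothesis \cite[Ass.~3.22]{Liu}, under which the derived Hilbert stacks are constructed. It holds for every projective degeneration and every vector bundle over one \cite[Lem.~3.23]{Liu}.

\subsection{Logarithmic $\DT_4$-theory for arbitrary pairs}
\begin{thm}[Orientations, Theorem \ref{thm-or}]\label{thm-A}
For every log Calabi-Yau snc pair $(X,D)$ of dimension $4$, restriction to the boundary makes $\dHilb_{\beta,\chi}(X|D)$ a canonically oriented exact $(-1)$-shifted Lagrangian over the stack of expansions. For every compactifiable Calabi-Yau snc degeneration $\mc X\to\bb A^1$ of $4$-folds, $\dHilb_{\beta,\chi}(\mc X/\bb A^1)$ is a canonically oriented exact $(-2)$-shifted symplectic fibration over the stack of expansions. These structures are compatible with base change and gluing.
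\end{thm}

Let $M=\dHilb^{\mathbf n}(D|\partial D)$ be a model of the boundary Hilbert stack of \cite{MR25}. Unlike the target used in \cite{Liu}, it is Deligne-Mumford, so its critical cohomology $H^*_\crit(M)$ is finite-dimensional. We fix a \emph{chart} of $M$ as in Proposition \ref{prp-chart}. This choice involves the boundary only.

\begin{thm}[Relative theory, \S\ref{sec-rel}]\label{thm-B}
There is an operator
\[
[\mathsf r_{X\to D}]^{\Lag}:H^*_\crit(M)\longrightarrow H^{\BM}_{2\chi-D\cdot\beta-*}(\Hilb_{\beta,\chi}(X|D)),
\]
compatible with pushforward along refinements of the cone structures for $(X|D)$.
\end{thm}

\subsection{The degeneration formula}
The central components of the stack of expansions of $\mc X$ are indexed by weighted $1$-complexes $\gamma$. A vertex $\nu$ of $\gamma$ determines a log Calabi-Yau snc pair $(Y_\nu,\partial Y_\nu)$, numerical data $\gamma(\nu)$, and a boundary Hilbert stack $M_\nu$. The edges determine a logarithmic diagonal $\Delta_\gamma\to\prod_\nu M_\nu$; see \S\ref{sec-diag}. We write the K\"unneth decomposition of its Lagrangian class as
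\[
\Delta_\gamma^{\Lag}=\sum_j\boxtimes_\nu\,\delta_{\gamma,\nu,j},\qquad \delta_{\gamma,\nu,j}\in H^*_\crit(M_\nu).
\]

\begin{thm}[Degeneration formula, \S\ref{sec-proof}]\label{thm-main}
Let $\mc X\to\bb A^1$ be a compactifiable Calabi-Yau snc degeneration of $4$-folds.
\begin{enumerate}
\item For $b\neq0$, we have $i_b^![\Hilb_{\beta,\chi}(\mc X/\bb A^1)]^\vir=[\Hilb_{\beta,\chi}(\mc X_b)]^\vir$.
\item There are Deligne-Mumford stacks $\mathsf H_\gamma$ with virtual classes, and proper morphisms
\[
\Hilb_{\beta,\chi}(\mc X/\bb A^1)_0\xleftarrow{\ a_\gamma\ }\mathsf H_\gamma\xrightarrow{\ b_\gamma\ }\prod_\nu\Hilb_{\gamma(\nu)}(Y_\nu|\partial Y_\nu),
\]
such that
\begin{align}
i_0^![\Hilb_{\beta,\chi}(\mc X/\bb A^1)]^\vir&=\sum_\gamma a_{\gamma*}[\mathsf H_\gamma]^\vir,\label{eq-dec}\\
b_{\gamma*}[\mathsf H_\gamma]^\vir&=\sum_j\boxtimes_\nu\,[\mathsf r_{Y_\nu\to\partial Y_\nu}]^{\Lag}(\delta_{\gamma,\nu,j}).\label{eq-split}
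\end{align}
\end{enumerate}
The last identity holds in Borel-Moore homology and the others in Chow groups.
\end{thm}

For $\alpha\in H^{\mathrm{even}}(\mc X)$, let $\mathrm{ch}_k(\alpha)=\pi_*(\mathrm{ch}_k(\OO_{\mf Z})\cup\alpha)$ be the descendent of the universal subscheme $\mf Z$. Put $\xi=\exp\sum_iu_i\,\mathrm{ch}_{k_i}(\alpha_i)$, with formal variables $u_i$.

\begin{coro}\label{coro-num}
For every projective Calabi-Yau snc degeneration of $4$-folds and $b\ne0$,
\[
\int_{[\Hilb_{\beta,\chi}(\mc X_b)]^\vir}\xi=\sum_{\gamma,j}\prod_\nu\int\xi\cap[\mathsf r_{Y_\nu\to\partial Y_\nu}]^{\Lag}(\delta_{\gamma,\nu,j}).
\]
\end{coro}
For example, this applies to a projective small resolution of a general pencil of sextic $4$-folds degenerating to the six coordinate hyperplanes.

\subsection{Related works and future directions}
Building on Joyce-Upmeier \cite{JU}, Karpov \cite{Kar} constructs canonical orientations for stable pairs on smooth, topologically locally trivial families. We need singular fibres and boundaries, and we argue algebraically. Two curves in a $4$-fold meet in codimension two in their parameters, so the determinant of their $\RHom$ is trivialized by Hartogs' theorem. The tool is Chow's moving lemma \cite{Rob}; related determinant lines are studied in \cite{Gor,Ross}. Our exactness argument extends the use of local cohomology in \cite[App.~C]{CZZ}.

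To avoid Joyce's conjecture \cite{JS,ABB}, we cover $M$ by a single critical locus. The fibres of the cover approximate $BO$, so it splits rationally. On the cover, a Lagrangian class is a real Euler class of the kind used in \cite{CL,BJ,OT2}. Gluing over a critical locus by means of Park's functoriality goes back to \cite{CZ,CZZ}; see \cite{CTZ,CO} for K-theoretic classes. The cutting and flattening of expansions in Section \ref{sec-deg} follow the strategy of \cite[\S8]{MR25}.

Our results hold for every choice of charts. We do not prove that the operator of Theorem \ref{thm-B} is independent of the chart, or that it agrees with the announced one. Nor do we compare our orientations with the total-space orientations of \cite{Liu}.

\subsection*{Conventions and Notation}
We work over $\bb C$. Chow groups and constructible sheaves have $\bb Q$-coefficients, and $\bb D_X$ is the Verdier dualizing complex. The base $\bb A^1$ may be replaced by a Zariski neighbourhood of $0$. Koszul signs in \eqref{eq-split} are absorbed in the classes $\delta_{\gamma,\nu,j}$.

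\section{Preliminaries}
\subsection{Expansions and Hilbert stacks}
A \emph{nodal family} is a flat quasi-projective morphism $\mf X\to B$ with snc fibres, \'etale locally of the form $\{xy=f\}\times\bb A^3$ with $f\in\OO_B$, together with a $B$-smooth divisor $\mf D$ in its smooth locus. It is \emph{Calabi-Yau} if $\omega_{\mf X/B}(\mf D)$ is trivialized.

We use the expansions of \cite{MR24,MR25}, with weights as in \cite[Rmk.~3.12]{Liu}. A \emph{weighted $1$-complex} has a curve class and an Euler characteristic at each vertex, and a positive integer on each edge or ray. A subscheme of its expansion is \emph{stable} if it is proper, algebraically transverse, and has these numerical data. A \emph{tube vertex} is a linear $2$-valent vertex whose weight is that of a subscheme pulled back along its $\bb P^1$-bundle. A stable subscheme is such a pullback there, since a globally generated sheaf on $\bb P^1$ with $\chi$ equal to its rank is trivial.

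A \emph{model} is a finite cone complex $T$ with a family $\Upsilon\to T$ of weighted $1$-complexes, combinatorially flat with reduced fibres. Up to tube vertices, we require that distinct points have distinct fibres, and that every complex carrying a stable subscheme of the given class occurs. Models exist, and their Hilbert stacks are separated Deligne-Mumford stacks of finite type, proper if the target is \cite{MR24,MR25}. The same holds for points and $0$-complexes. We take all models compactifiable in the sense of \cite{Liu}.

Write $\mc A_T$ for the Artin fan. A \emph{refinement} of $T$ is a subdivision with a passage to finite-index sublattices; it induces a proper birational morphism of Artin fans. A stack is \emph{admissible} if it is the quotient of a quasi-affine scheme by a torus. After barycentric subdivisions, a smooth $T$ is a subcomplex of an orthant, so $\mc A_T$ is admissible. We always arrange this. By the Borel construction and Jouanolou's trick, an admissible stack has smooth covers by affine schemes with arbitrarily highly connected fibres. We call these \emph{approximations}.

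The following facts use neither the local hypothesis nor Joyce's conjecture.

\begin{thm}[{\cite[Lem.~3.6, 3.8, 3.24, Thm.~3.13(1)(2), Prop.~3.25(1), 4.1]{Liu}, after \cite{CZZ}}]\label{thm-liu}
The universal expansions of log Calabi-Yau pairs and Calabi-Yau degenerations are Calabi-Yau nodal families. So are the pieces $\mf Y_\nu$ obtained by cutting along double loci over a central component. Let $L$ and $M$ be the derived Hilbert stacks of such a family and of its boundary.
\begin{enumerate}
\item $M\to B$ is $(-1)$-shifted symplectic and $L\to M$ is Lagrangian over $B$. The tangent complexes are $\RHom(I,I)_0[1]$, paired by Serre duality. If $\mf D=\emptyset$, then $L\to B$ is $(-2)$-shifted symplectic.
\item The derived Hilbert stack of the glued family is the Lagrangian intersection of the product of those of the $\mf Y_\nu$ with the diagonal.
\end{enumerate}
\end{thm}

\subsection{Exact and locked forms}
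Put $\mc J(X/B)=R\Gamma(X,\fib(d:\OO_X\to\bb L_{X/B}))$. An exact $(-1)$-shifted $2$-form on $M$ is a point $\lambda$ of $\mc J(M/B)$. An exact isotropic structure on $L\to M$ is a path $\lambda\sim0$ in $\mc J(L/B)$. For a function $w$ on $B$, a \emph{$w$-locked} $(-2)$-shifted $2$-form on $L$ is a path $w\sim0$ in $\mc J(L/B)$; it is exact if $w=0$. We use the following results of Park.

\begin{thm}[{\cite[Introduction, Thm.~5.2.2]{P24}}]\label{thm-park}\leavevmode
\begin{enumerate}
\item A $w$-locked form is a function on the deformation of $L\to B$ to its normal bundle. It equals $t^{-2}w$ for $t\neq0$, and the quadratic form of $\bb T_{L/B}[1]$ for $t=0$.
\item An oriented exact $(-2)$-shifted symplectic fibration $g:L\to B$, with $L_\cl$ quasi-projective, has a bivariant pullback $\sqrt{g^!}$ on Chow groups.
\item Let $L\leftarrow\Lambda\xrightarrow{f}L'$ be an oriented Lagrangian correspondence of two such fibrations $g,g'$. If $\Lambda_\cl=L_\cl$ and $f$ is quasi-smooth, then $\sqrt{g^!}=f^!\sqrt{g'^!}$.
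\end{enumerate}
\end{thm}
We put $[L]^\vir=\sqrt{g^!}[B]$. For Deligne-Mumford $L$ see \cite[App.~A]{P21}, and for proper pushforward in that case see the proof of \cite[Thm.~5.3]{Liu}.

\subsection{Orientations and signs}\label{sec-sign}
Tangent complexes are relative to the base. An orientation of $M$ is a square root $\Theta$ of $\det\bb T_M$. An orientation of a Lagrangian $L\to M$ is an isomorphism $\det\bb T_L\cong\Theta|_L$ whose square is the canonical one. The intersection of two oriented Lagrangians is oriented \cite{ABB}.

These constructions involve constants depending only on ranks, which we fix as follows. We give $\Theta$ a degree $n\in\bb Z$ and consider only Lagrangians of rank $\equiv n\pmod 2$. For Hilbert stacks, $n$ is the total length. Call linear data \emph{split} if they have the form
\[
\bb T_M=Q\oplus Q^\vee[-1],\qquad \bb T_L=P\oplus\fib(P\to Q)^\vee[-2]
\]
for a map of complexes $P\to Q$ with $\rk Q=n$. They have a standard orientation with $\Theta=\det Q$. For $Q=0$ it is the one making $P$ positive in the sense of \cite{OT1}. Products, opposites and intersections of split data are split. We choose the constants so that standard orientations induce standard ones. An identity of orientations which holds up to a constant depending only on ranks can then be checked on split data.

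\section{Orientations and exactness for Hilbert schemes of curves}
\subsection{Moving perfect complexes}
Call a closed subset \emph{small} if it has codimension at least $3$. In dimension at most $2$ this means empty. Let $V$ be a smooth projective variety. A \emph{move} of a perfect complex $G$ on $V$ consists of the following.
\begin{itemize}
\item Perfect complexes $G'$ on $V\times\bb A^1$ and $G''$ on $V\times H$, where $H$ is a special linear group, with isomorphisms $G\cong G'_1$ and $G'_0\cong G''_{\mathrm{id}}$.
\item A small subset $Z'\subset V$, the \emph{track}, with $\Supp G'\subset Z'\times\bb A^1$.
\item A closed subset $Z''\subset Z'$, the \emph{residue}, such that $\{g:x\in\Supp G''_g\}$ is small in $H$ for every $x\notin Z''$.
\end{itemize}
A move pulls back to a move whenever the preimage of its track is small.

\begin{lem}\label{lem-move}
Let $G$ have small support, and let $\pi_j:V_j\to V$ be finitely many morphisms from projective varieties. There is a move of $G$ such that every $\pi_j^{-1}Z''$ is small, and $\pi_j^{-1}Z'$ is small whenever $\pi_j^{-1}\Supp G$ is.
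\end{lem}
\begin{proof}
Include $\mathrm{id}_V$ among the $\pi_j$, and put $G_0=G$ and $d=\dim V$. Given $G_i$, take a general linear projection $\phi_i:V\to\bb P^d$, which is finite and flat, and set $G_{i+1}=\fib(\phi_i^*\phi_{i*}G_i\to G_i)$.

Completed stalks show that $x\in\Supp G_{i+1}$ only in two cases. Either $\phi_i(x)=\phi_i(y)$ for some $y\ne x$ in $\Supp G_i$, or $x\in\Supp G_i$ and $\phi_i$ is ramified at $x$. For $x\neq y$, the condition $\phi_i(x)=\phi_i(y)$ has codimension $d$ among projections. A general projection is \'etale at any given finite set. Hence, inductively,
\[
\dim\pi_j^{-1}\Supp G_{i+1}\le\max\{\dim V_j-3,\ \dim\pi_j^{-1}\Supp G_i-1\},
\]
where a negative bound means that the set is empty.

For $l\gg0$ take $Z''=\Supp G_l$ and $Z'=\bigcup_{i\le l}\Supp G_i$. The complex $G$ has a filtration with graded pieces $\phi_i^*\phi_{i*}G_i[i]$ for $i<l$, and $G_l[l]$. Let $G'$ be its Rees family, and for $g\in SL_{d+1}$ put $G''_g=G_l[l]\oplus\bigoplus_{i<l}\phi_i^*g^*\phi_{i*}G_i[i]$. This is a move since $SL_{d+1}$ acts transitively on $\bb P^d$.
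\end{proof}

\subsection{Trivializing the determinant line}
Put $\Det_V(F,G)=\det\RHom_V(F,G)$. If the supports are disjoint, this line has a tautological generator. Let $T$ be a product of affine lines and special linear groups, and let $S$ be smooth. Every line bundle and every unit on $S\times T$ comes from $S$. So the restrictions of a line bundle to the slices $S\times\{t\}$ are canonically identified. We call this \emph{transport}.

Let $\dim V\le4$ and let $F,G$ have small support. Then $\chi(F,G)=0$ by Riemann-Roch, so these lines produce no Koszul signs. Take a move of $G$ whose residue misses $\Supp F$. As $\dim\Supp F\le1$, the tautological generator of $\Det_V(F,G''_g)$ is defined outside codimension $2$ in $H$, and therefore extends over $H$. Evaluate it at the identity and transport it along $\bb A^1$. This gives a generator
\[
\tau_V(F,G)\in\Det_V(F,G).
\]

\begin{lem}\label{lem-tau}
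The generator $\tau_V$ is independent of the move, and can also be computed by moving $F$. It is compatible with the following.
\begin{enumerate}
\item[(a)] Serre duality $\RHom(F,G)^\vee\cong\RHom(G,F\otimes\omega_V)[\dim V]$.
\item[(b)] The triangle $\RHom_V(F,G(-D))\to\RHom_V(F,G)\to\RHom_D(F|_D,G|_D)$, for a smooth divisor $D$ on which both restrictions have small support.
\item[(c)] Pullback along a morphism $\pi:V'\to V$ of smooth projective varieties of dimension at most $4$ which is an isomorphism or a $\bb P^1$-bundle over a neighbourhood of the supports.
\end{enumerate}
\end{lem}
\begin{proof}
Given two moves of $G$, use Lemma \ref{lem-move} to move $F$ so that its residue misses both tracks and its track misses both residues. Pair this move with either move of $G$, and write $H_F,H_G$ for the groups. The supports meet only in codimension at least $3-1$ over $\bb A^1\times H_G$ and $H_F\times\bb A^1$, and at least $\min(3-1,6-4)$ over $H_F\times H_G$. The tautological generator extends over all three spaces. The extensions agree on their overlaps, since they do so generically. Transport on $\bb A^1\times\bb A^1$ is independent of the path. Hence each move of $G$ gives the same generator as the move of $F$. The same argument applies with $F$ and $G$ exchanged.

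The isomorphisms in (a), (b) and (c) exist along a move of $G$, preserve tautological generators, and commute with transport. This proves (a). For (b) and (c), choose the track to have small preimage in $D$ or $V'$.
\end{proof}

By (c), $\tau$ is defined for complexes with small proper support on smooth quasi-projective varieties, using any smooth compactification.

Now let $\mf X\to S$ be a nodal family. Call a perfect complex \emph{transverse} if its support is proper over $S$, with fibres of dimension at most $1$ meeting $\mf D$ and the singular locus in finite sets. Let $X$ be a fibre, with normalization $Y$ and singular locus $E$. Using $0\to\OO_X\to\OO_Y\to\OO_E\to0$, define
\begin{equation}\label{eq-nodal}
\tau_X=\tau_Y\otimes\tau_E^{-1}\in\Det_X(F,G)
\end{equation}
for transverse $F,G$.

Identity \eqref{eq-nodal} then also holds for a partial normalization along some components of $E$. Property (b) holds for the fibre of $\mf D$, which misses $E$. By (c), inserting a $\bb P^1$-bundle along a component of $E$ or of $\mf D$ does not change $\tau_X$. Finally, (a) holds on $X$. Indeed, by (b) for the two copies $E_1,E_2\subset Y$ of $E$, the generators are also compatible with
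\[
0\to\OO_Y(-E_1-E_2)\to\OO_X\to\OO_E\to0.
\]
Serre duality exchanges the triangles given by these two sequences, so (a) for $X$ follows from (a) for $Y$ and $E$.

\begin{prp}\label{prp-cont}
Let $S$ be of finite type, and let $F,G$ be transverse complexes on a nodal family over $S$. Then $s\mapsto\tau(F_s,G_s)$ is continuous in the analytic topology. The same holds on a smooth quasi-projective family of $3$-folds, for supports finite over $S$.
\end{prp}
\begin{proof}
It suffices to prove that $\tau$ is regular when $S$ is a smooth curve. For smooth $S$ it is then separately holomorphic in \'etale coordinates, hence holomorphic. In general, a resolution of $S_{\mathrm{red}}$ is a topological quotient map.

Let $S$ be a smooth curve and $s_0\in S$. Normalize along the components of the singular locus that dominate $S$. By \eqref{eq-nodal}, we reduce to a smooth family of $3$-folds or a nodal family with smooth general fibre. In the second case the total space has transversal $A_k$-singularities. Resolving them inserts chains of $\bb P^1$-bundles, which changes neither the determinant line nor $\tau$. So we may assume that the total space is smooth and connected.

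Compactify it to a smooth projective $V\to\overline S$, and extend $F,G$ with small supports. Then $\dim\Supp F\le2$. Choose smooth compactifications, mapping to $V$, of the components and double loci of the original fibre over $s_0$. Move $G$ on $V$ so that the residue misses $\Supp F$ and the track has small preimage in each of these compactifications.

The support of $F$ has fibres of dimension at most $1$ over $S$. So the tautological generator of the relative determinant line of $(F,G'')$ extends over $S\times H$. Transport gives a regular generator $\tau_S$ on $S$. For all but finitely many $s$, the move restricts to a move on the smooth fibre $V_s$, so $\tau_S(s)=\tau(F_s,G_s)$. It also pulls back to a move on each chosen compactification. The isomorphism in \eqref{eq-nodal} preserves tautological generators and commutes with transport, so $\tau_S(s_0)=\tau(F_{s_0},G_{s_0})$. Thus $\tau=\tau_S$ near $s_0$.
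\end{proof}

\subsection{Local cohomology of the de Rham complex}
Write $\DR$ for the Hodge-completed derived de Rham complex.

\begin{lem}\label{lem-dr}
Let $Y\to T\to B$ be morphisms of derived schemes almost of finite type, with $B$ classical and $Y\to T$ smooth of relative dimension $3$. If $Z\subset Y$ is closed and quasi-finite over $T$, then $R\Gamma_Z\DR(Y/B)$ lies in degrees $\ge6$.
\end{lem}
\begin{proof}
The claim is local, so assume that everything is affine and $Y$ is \'etale over $\bb A^3_T$. Without its filtration, $\DR$ depends only on the classical truncation. It is computed by the de Rham complex of the formal completion in a smooth $B$-scheme; see \cite{Bha} and \cite[\S6]{P24}.

Embed $T$ in a smooth affine $B$-scheme $P$. Let $T_i$ be its infinitesimal neighbourhoods, and $Y_i\to\bb A^3_{T_i}$ the \'etale lifts of $Y$. Then $\DR(Y/B)$ has a finite filtration with graded pieces $R\lim_i\Omega^p_{P/B}\otimes\Omega^\bullet_{Y_i/T_i}[-p]$, for $p\ge0$. Since $R\lim$ is left exact and commutes with $R\Gamma_Z$, we may assume $T=B=\operatorname{Spec}A$.

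The extended \v Cech complex now represents $R\Gamma_Z\Omega^\bullet_{Y/T}$ by a bounded complex $K$ of flat $A$-modules, compatible with base change. For a residue field $\kappa$, the complex $K\otimes\kappa$ is the de Rham cohomology of a smooth $3$-fold with finite support, so it lies in degree $6$. We show by Noetherian induction on the support that $K\otimes N$ lies in degrees $\geq 6$ for every finite module $N$. It suffices to treat $N=A/\mf p$. This embeds in $\kappa(\mf p)$, and the quotient is a union of finite modules with smaller support. The long exact sequence proves the claim. Now take $N=A$.
\end{proof}

\subsection{The oriented exact structures}
\begin{thm}\label{thm-or}
In Theorem \ref{thm-liu}, $M\to B$ and $L\to M$ are canonically exact and oriented, and the exact form of $M$ vanishes at closed points. These structures are compatible with base change, with the gluing of Theorem \ref{thm-liu}(2), and with insertion of tube components.
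\end{thm}
\begin{proof}
\step{Step 1. Exactness.}
We work smooth-locally on $B$. Let $I$ be the universal complex over a derived test scheme $S$; it is trivialized off the subscheme $Z$. The forms of \cite{CZZ,Liu} are obtained from the supported Chern character
\[
\mathrm{ch}_2(I)\in R\Gamma_Z\,\mathrm{Fil}^2\DR(\mf X_S/B)[4]
\]
by integrating against the volume form. The Lagrangian structure comes from a null-homotopy of restriction to $\mf D$ followed by integration. Both integration and this null-homotopy are defined on the whole filtered complex $\DR$.

Lemma \ref{lem-dr} applies to $\mf D_S\to S$. It also applies \'etale locally on $\mf X_S$. At a node, project to $\{xy=f\}$, over which $Z$ is quasi-finite by transversality. At a smooth point, project to $\bb A^1_S$ by a general function. Hence $R\Gamma_Z\DR[4]$ has contractible underlying space, for both $\mf X$ and $\mf D$.

So $\mathrm{ch}_2(I)$ lifts to $R\Gamma_Z(\DR/\mathrm{Fil}^2)[3]$, uniquely up to contractible choice. Integrating this lift gives the exact structures. By uniqueness, the lifts descend and commute with base change and with restriction to components and double loci. This gives compatibility with gluing. At a closed point, $H^3_Z(\DR)=0$, and $H^4_Z(\Omega^{\ge2}_D)=0$ by depth. So the lift on the boundary is zero there.

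\step{Step 2. Orientations.}
Put $F=\OO_Z$, a transverse complex. At a closed point let $P=R\Gamma(F)$ and $Q=R\Gamma(F|_D)$. The triangle $I\to\OO\to F$ filters the tangent complexes, with graded pieces
\begin{align*}
\bb T_L&:\quad P,\quad \RHom_X(F,F)[1],\quad \fib(P\to Q)^\vee[-2],\\
\bb T_M&:\quad Q,\quad \RHom_D(F|_D,F|_D)[1],\quad Q^\vee[-1].
\end{align*}
These filtrations exist in families and respect restriction and duality. The outer pieces form split data. On the middle pieces, the trace-free pairing differs from the Serre pairing of $F$ by a fixed sign and a term $\mathrm{tr}(a)\mathrm{tr}(b)$. This term vanishes on cohomology, because one factor has degree at most $2$ and $H^i_Z(\OO)=0$ for $i<3$.

Trivialize the determinants of the middle pieces by $\tau(F,F)$, and give the outer pieces their standard orientation. This gives $\det\bb T_M\cong(\det Q)^2$ and $\det\bb T_L\cong\det Q$. The middle part of the Lagrangian triangle is
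\[
\RHom_X(F,F)^\vee[-4]\cong\RHom_X(F,F(-D))\to\RHom_X(F,F)\to\RHom_D(F|_D,F|_D).
\]
It preserves $\tau$ by (a) and (b), so we have defined an orientation at each point. It is continuous by Proposition \ref{prp-cont}. Orientations are trivializations of $\mu_2$-gerbes and $\mu_2$-torsors, so continuous ones are algebraic by the comparison theorem for \'etale cohomology.

Compatibility with gluing holds on the middle pieces by \eqref{eq-nodal}, and on the outer pieces by \S\ref{sec-sign}. The middle pieces have rank zero and introduce no further signs.

\step{Step 3. Tubes.}
Let $c:\mf X'\to\mf X$ contract tube components. Then $Rc_*\OO=\OO$, so $c^*$ preserves tangent complexes. It induces an \'etale map of derived Hilbert stacks. This map is bijective on the fibres over $B$ by stability, hence is an equivalence. The map $c$ identifies the boundaries and preserves volume forms and traces. So the exact structures agree, by the uniqueness in Step 1. It also preserves $P$, $Q$ and $\tau$, and hence the orientations.
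\end{proof}

\section{Lagrangian classes and the relative theory}
In this section $B$ is a smooth admissible stack of dimension $0$. We fix an oriented exact $(-1)$-shifted symplectic fibration $(M,\lambda)$ over $B$ such that $\lambda$ vanishes at closed points. We assume that $M_\cl$ is separated, Deligne-Mumford, and quasi-projective over $B$. Put $\overline M=(M,-\lambda)$. Let $\varphi_M$ be the perverse pullback of $\bb Q_B$ \cite[Thm.~A]{KKPS}, and set $H^*_\crit(M)=H^*(M,\varphi_{\overline M})$.

\subsection{Charts}
Let $U\to B$ be smooth with $U$ affine, and let $s$ be a section of a bundle $N$ of rank $k$, with derived zero locus $Z(s)$. A function $w$ and a map $\alpha:N\to\Omega_{U/B}$ with $dw=\alpha(s)$ define a point $(w,\alpha)$ of $\mc J(Z(s)/B)$. Here $\alpha$ is read as a $1$-form of degree $-1$ on the Koszul algebra.

\begin{defi}
A \emph{chart} consists of such data, an open subscheme $C\subset Z(s)$ along which $\alpha$ is fibrewise injective, a smooth $B$-morphism $p:C\to M$, and a path $p^*\lambda\sim(w,\alpha)$.
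\end{defi}

Then $C_\cl$ is open in the relative critical locus of $w$, with d-critical structure $p^*\lambda$. Relative to $U$ the form $\alpha$ is zero, so we obtain a path $\eta:w\sim p^*\lambda$ in $\mc J(C/U)$. It makes
\begin{equation}\label{eq-lag}
C\longrightarrow M\times_BU
\end{equation}
a Lagrangian over $U$. Indeed, non-degeneracy concerns a map $N\to(T_{U/B}/T_{C/M})^\vee$ between bundles of rank $k$, whose composite with the inclusion into $\Omega_{U/B}$ is $\alpha$. Let $\mf o$ be the rank one local system of orientations of \eqref{eq-lag}.

Put $U^+=\{\re w\ge0\}$ and $\Phi_w=\iota^!\bb Q_{U^+}$, where $\iota:C\to U$. This is the Verdier dual of the half-space description of vanishing cycles, which are self-dual. Perverse pullback commutes with smooth pullback and is given by vanishing cycles on a relative critical locus \cite[Thm.~A]{KKPS}. So we have
\begin{equation}\label{eq-phi}
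p^*\varphi_M\cong\Phi_w[k]\otimes\mf o.
\end{equation}
We use $(-w,-\alpha)$ as a chart of $\overline M$.

\begin{prp}\label{prp-chart}
There is a chart with $k\equiv n\pmod4$, together with linear maps
\[
\sigma^*:\Hom(p^*F,p^*G)\to\Hom(F,G)
\]
for constructible complexes $F,G$ on $M$. They satisfy $\sigma^*p^*=\mathrm{id}$ and commute with composition and tensor products.
\end{prp}
\begin{proof}
\step{Step 1. A zero locus.}
Approximating $B$ and applying Jouanolou's trick, choose a smooth $J_\cl\to M_\cl$ with $J_\cl$ affine and with $(2\dim M+8)$-connected fibres. It extends to a smooth $J\to M$. Indeed, the obstructions along the Postnikov tower lie in higher coherent cohomology of $J_\cl$.

Embed $J$ in an affine scheme $U_0$ smooth over $B$. The embedding is quasi-smooth, since $\bb T_M$ has amplitude $[0,1]$. Its normal bundle extends to a bundle $N_0$ on an \'etale neighbourhood \cite[Tag~07M5]{SP}. Lifting the conormal generators and shrinking, we get $J=Z(s_0)$. Represent $\lambda$ by a cocycle on the Koszul algebra. Every $1$-form of degree $-1$ is $du+\alpha_0$, with $u\in N_0^\vee$ and $\alpha_0\in N_0^\vee\otimes\Omega_{U_0/B}$. Subtracting the boundary of $u$ gives $\lambda\sim(w_0,\alpha_0)$.

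\step{Step 2. Adding all quadratic terms.}
Choose $r$ with $\dim M<r\le\dim M+4$ and $\rk N_0+r\equiv n\pmod4$. Let $\mc S$ be the tautological rank $r$ bundle on $G_r=GL_{2r}/(GL_r\times GL_r)$. On $U_0\times\Tot(\mc S)$, let $s$ be the sum of $s_0$ and the tautological section, in $N=N_0\oplus\mc S$. Let $U$ be the total space of $\operatorname{Sym}^2N^\vee$, with tautological form $h$. Then $Z(s)\subset U$ is a vector bundle over $J\times G_r$.

Write $h=\sum h_{ij}y_i\otimes y_j$ with $h_{ij}=h_{ji}$ and $y_i\in N^\vee$, and put $s_i=y_i(s)$. Adding the boundary of $\frac12\sum(h_{ij}s_iy_j,\ h_{ij}y_i\,dy_j)$ replaces $(w_0,\alpha_0)$ by
\[
w=w_0+\tfrac12h(s,s),\qquad \alpha=\alpha_0+\sum h_{ij}y_j\,ds_i+\tfrac12\sum s_iy_j\,dh_{ij}.
\]
Let $C\subset Z(s)$ be the locus where $\alpha$ is injective. This is our chart.

\step{Step 3. The fibres of $p$.}
At a point of $Z(s)$, put $K=\operatorname{im}(ds)=\operatorname{im}(ds_0)\oplus\mc S$. The pairing of $\operatorname{coker}(ds)$ with $\ker(ds)$ given by $\alpha$ is pulled back from the symplectic form along a smooth map. So it has no kernel on $\operatorname{coker}(ds)$, and $\ker\alpha\subset K$. Moreover, $\alpha\circ ds$ is the Hessian of $w$. It descends to the form $\mathrm{Hess}(w_0)+h|_K$ on $K$. Thus $C$ is the locus where this form is non-degenerate.

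Fix $x\in M$. The rank $m\ge r$ of $K$ is constant over $x$. Up to an affine bundle, the fibre $C_x$ is the $GL_m/O_m$-bundle of non-degenerate forms on $K$ over $J_x\times G_r$. The map $J_x\times G_r\to BGL_m$ classifying $K$ is $2r$-connected. Hence so is its base change $C_x\to BO_m$. Therefore the monomials $c^I$ in $c_2(\mc S),c_4(\mc S),\dots$ of degree $|I|<2r$ form a basis of $H^{<2r}(C_x,\bb Q)$.

\step{Step 4. The maps $\sigma^*$.}
The complex $\mc K=p_!p^!\bb Q_M$ has stalks $H_*(C_x)$, and the diagonal of $p$ makes it a cocommutative coalgebra. We have $\Hom(p^*F,p^*G)=\Hom(F\otimes\mc K,G)$. Composition and tensor product are computed through the coproduct.

By Step 3, the fibre of $(c^I):\mc K\to\bigoplus_I\bb Q_M[|I|]$ lies in degrees $\le-2r$. As $M$ has cohomological dimension at most $2\dim M<2r$, we obtain
\[
H^0(M,\mc K)=\bigoplus_IH^{|I|}(M),\qquad H^0(M,\mc K\otimes\mc K)=\bigoplus_{I,I'}H^{|I|+|I'|}(M).
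\]
Let $\sigma:\bb Q_M\to\mc K$ pair to $1$ with the monomial $1$, and to $0$ with the others. It kills every monomial of positive degree, those of degree $\ge2r$ for dimension reasons. By the second equality, its coproduct is $\sigma\otimes\sigma$. Let $\sigma^*$ be precomposition with $\sigma$.
\end{proof}

From now on a chart includes $\sigma$. On a product of fibrations we use the product chart and $\boxtimes\sigma$.

\subsection{Euler classes of locked fibrations}
Let $U_1\to U$ be a morphism from an affine scheme of pure dimension. Let $\widetilde L\to U_1$ be a $w$-locked $(-2)$-shifted symplectic fibration of even rank, with $\widetilde L_\cl$ quasi-projective and with symmetric obstruction theory $\bb E$.

Take a torsor $L'\to\widetilde L_\cl$ under a vector bundle, with $L'$ affine, and let $\Omega'$ be its relative cotangent bundle. The cotangent triangle splits, so $\bb E'=\bb E\oplus\Omega'\oplus\Omega'^\vee[2]$ is a symmetric obstruction theory on $L'$. Another splitting changes it by a unipotent isometry.

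A \emph{Kuranishi chart} consists of such an $L'$, an affine \'etale neighbourhood $A$ of a closed embedding $L'\subset\bb A^m_{U_1}$, and an orthogonal bundle $(E,q)$ on $A$ with a section $s$. We require that $s$ generates the ideal $\mc I$ of $L'$, that $q(s)=w$, and that the obstruction theory $[T_{A/U_1}\to E\to\Omega_{A/U_1}]$ is identified with $\bb E'$.

Choose a maximal positive real subbundle $E_{\bb R}$ and write $s=s_++is_-$. Then $\re w=|s_+|^2-|s_-|^2$. So on the preimage of $U^+$ under $a:A\to U$, the section $s_+$ vanishes only along $L'$. This gives a localized Euler class
\[
e(E_{\bb R},s_+)\in H^{\rk E}_{L'}(A,a^*\bb Q_{U^+}\otimes\mathrm{or}),
\]
where $\mathrm{or}$ is the orientation system of $E_{\bb R}$, equivalently of $\bb E$. As $U$ is smooth, the fundamental class $[A]$ defines a transformation $a^*[2\dim A-2\dim U]\to a^!$. Apply it and descend along the affine bundle $L'\to\widetilde L_\cl$. Writing $g:\widetilde L\to U$, we obtain
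\[
[\widetilde L]=e(E_{\bb R},s_+)\cap[A]\in H^*(\widetilde L,g^!\bb Q_{U^+}\otimes\mathrm{or}).
\]

\begin{lem}\label{lem-kur}
Kuranishi charts exist, and $[\widetilde L]$ is independent of the choice.
\end{lem}
\begin{proof}
\step{Existence.}
Compare \cite{OT2} for the absolute case. Take an embedding $L'\subset A=\bb A^m_{U_1}$ and a self-dual resolution $[V^\vee\to E\xrightarrow{\partial}V]$ of $\bb E'$ \cite[Prop.~4.1]{OT1}. The obstruction theory is a chain map $\phi$ to $[\mc I/\mc I^2\to\Omega_{A/U_1}|_{L'}]$. After adding acyclic hyperbolic complexes, $\phi^0$ is surjective with free kernel $K$.

Choose a retraction $\pi:V\to K$, and add $\rk K$ coordinates to $A$ which vanish on $L'$. Replace $\phi^0$ and $\phi^{-1}$ by $(\phi^0,\pi)$ and $(\phi^{-1},\pi\partial)$. Now $\phi^0$ is an isomorphism, so $\phi^{-1}$ is surjective. On an \'etale neighbourhood, extend $(E,q)$ and lift $\phi^{-1}$ to a section $s$ generating $\mc I$.

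Pull the function of Theorem \ref{thm-park}(1) back to the deformation to the normal cone of $L'\subset A$. This gives $w\equiv q(s)\pmod{\mc I^3}$. Hence $w-q(s)=q'(s)$ for some $q'\in\mc I\cdot\operatorname{Sym}^2E^\vee$. Replace $q$ by $q+q'$ and shrink $A$.

\step{Independence.}
Given a decomposition $\OO_A^m=V\oplus V'$, the data
\[
(A\times\bb A^m,\ E\oplus V'\oplus V'^\vee,\ s\oplus\mathrm{pr}_{V'})
\]
form a Kuranishi chart on $\Tot(V|_{L'})$. It gives the same class by the Thom isomorphism. The fibre product of two torsors $L'$ is a vector bundle over each, so we may assume that two given charts have the same $L'$. After adding coordinates, their embeddings differ by an automorphism of affine space. So we may assume that they have the same $A$.

Let $\psi$ be a chain map between the resolutions $[T\xrightarrow{\partial_i^\vee}E_i\xrightarrow{\partial_i}\Omega]$ representing the identity of $\bb E'$. Since $E_2\to\mc I/\mc I^2$ is onto, a homotopy $\Omega\to E_2$ makes $\psi$ commute strictly with the maps $\phi$. In particular $\psi^0=1$. Since $\psi^\vee\psi$ is homotopic to $1$, a further homotopy $E_1\to T$ gives $\psi^{-2}=1$, without affecting the first condition.

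Then the middle component $\psi_E$ is an isomorphism. Moreover $\psi_E^\vee\psi_E=1+u+u^\vee$, where $u=\kappa\partial_1$ for some $\kappa:\Omega\to E_1$ with $\partial_1\kappa=0$. As $u^2=uu^\vee=0$, this endomorphism is unipotent. Lift $\psi_E$ to $A$ and correct it by an element of $\mc I\cdot\Hom(E_1,E_2)$, so that it commutes with the surjections onto $\mc I$.

We now have one bundle and one section, with two forms satisfying $q_1(s)=q_2(s)=w$. By unipotence, $(1-t)q_1+tq_2$ is non-degenerate along $L'$ for all $t$, with constant determinant. Homotopy invariance of the Euler class proves the lemma.
\end{proof}

\subsection{The relative logarithmic theory}\label{sec-rel}
Let $B_1\to B$ be a morphism from an admissible stack of pure dimension. Let $L\to M\times_BB_1$ be an oriented exact Lagrangian of rank $v$, quasi-projective over $B_1$, and write $f:L\to M$.

First let $B_1$ be an affine scheme, and put $U_1=U\times_BB_1$. Then $\widetilde L=L\times_MC$ is the intersection over $U_1$ of the base changes of $L$ and of \eqref{eq-lag}. So it is symplectic over $U_1$, it is $w$-locked by the path $w\sim\lambda\sim0$, and its orientation system is $\mf o$. Its rank $v-k$ is even. By \eqref{eq-phi}, the class $[\widetilde L]$ is a morphism $p^*f_!\bb Q_L[v+2\dim B_1]\to p^*\varphi_M$.

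\begin{defi}\label{def-class}
The \emph{Lagrangian class} is $[L]=\sigma^*[\widetilde L]\in H^{-v-2\dim B_1}(L,f^!\varphi_M)$.
\end{defi}

Kuranishi charts pull back along morphisms to $B_1$, so $[L]$ commutes with smooth pullback. For an admissible $B_1$, we descend $[L]$ from a sufficiently connected approximation. Fibre products show that the choice of approximation is immaterial. The class is preserved by pushforward along proper birational base changes of $B_1$. This follows from the projection formula, since Euler classes pull back and fundamental classes push forward.

We use Massey's form of the Thom-Sebastiani theorem \cite{Mas}, dualized. For $\widetilde w=w_1\boxplus w_2$, restriction from $\{\re\widetilde w\ge0\}$ to $\{\re w_1\ge0\}\times\{\re w_2\ge0\}$ induces an isomorphism
\begin{equation}\label{eq-ts}
\Phi_{\widetilde w}\xrightarrow{\ \sim\ }\Phi_{w_1}\boxtimes\Phi_{w_2}.
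\end{equation}
Take $\widetilde w=(-w)\boxplus w$, which vanishes on the diagonal $\delta:U\to U\times U$. Pullback of cohomology with supports gives
\[
\widetilde\mu:\Phi_{-w}\otimes\Phi_w\cong\delta^*\Phi_{\widetilde w}\longrightarrow\iota^!\bb Q_U=p^*\bb D_M[-2k].
\]
Using \eqref{eq-phi} and $\mf o^{\otimes 2}=\bb Q$, put $\mu=\sigma^*\widetilde\mu:\varphi_{\overline M}\otimes\varphi_M\to\bb D_M$. Define
\[
[L]^{\Lag}:H^*_\crit(M)\to H^{\BM}_{v+2\dim B_1-*}(L),\qquad\theta\longmapsto\mu(\theta\otimes[L]).
\]
Under \eqref{eq-ts}, the Euler class of a product of Kuranishi charts becomes the product of the Euler classes. The pairing $\widetilde\mu$ is multiplicative as well, since it is built from restrictions. Hence
\begin{equation}\label{eq-kun}
\Big[\prod_\nu L_\nu\Big]^{\Lag}=\boxtimes_\nu\,[L_\nu]^{\Lag}\quad\text{on}\quad H^*_\crit\Big(\prod_\nu M_\nu\Big)=\bigotimes_\nu H^*_\crit(M_\nu).
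\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $B$ be the smooth stack of rank-zero expansions of the boundary underlying $M$. Refine the model of $(X|D)$ so that $B_1=\Exp_{\beta,\chi}(X|D)$ maps to $B$. The universal boundary is then pulled back from $B$ \cite[\S\S3.6--3.8]{MR25}. By Theorem \ref{thm-or}, the construction applies to $L=\dHilb_{\beta,\chi}(X|D)$, with $v=2\chi-D\cdot\beta$ and $\dim B_1=0$. Put $[\mathsf r_{X\to D}]^{\Lag}=[L]^{\Lag}$. A refinement of the cone structures is a proper birational base change followed by an insertion of tubes. The first preserves $[L]$ as noted above, and the second by Theorem \ref{thm-or}.
\end{proof}

\subsection{Gluing over different bases}
\begin{thm}\label{thm-glue}
Let $L_1\to\overline M\times_BB_1$ and $L_2\to M\times_BB_2$ be Lagrangians as above, with Deligne-Mumford truncations and with $B_2\to B$ flat. Regard $L_{12}=L_1\times_ML_2$ as an oriented exact symplectic fibration over $B_{12}=B_1\times_BB_2$. Then
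\[
\mu([L_1]\otimes[L_2])=[L_{12}]^\vir\in H^{\BM}_*(L_{12}).
\]
In particular, if $f_1:L_1\to M$ is proper, then $[L_{12}]^\vir$ pushes forward to $[L_2]^{\Lag}(f_{1*}[L_1])$.
\end{thm}
\begin{proof}
Passing to approximations, we may assume that $B_1$ and $B_2$ are affine. By Proposition \ref{prp-chart}, it suffices to prove that
\begin{equation}\label{eq-cover}
\widetilde\mu([\widetilde L_1]\otimes[\widetilde L_2])=p^*[L_{12}]^\vir.
\end{equation}

\step{Step 1. The left side is an Euler class.}
Take Kuranishi charts $(A_i,E_i,s_i)$, and put $E=E_1\oplus E_2$ and $s=s_1\oplus s_2$. Then $q(s)=\widetilde w$ on $A_1\times A_2$, and $e(E_{\bb R},s_+)$ corresponds under \eqref{eq-ts} to the product of the two Euler classes. Pullback along $\delta$ restricts it to $A=A_1\times_UA_2$, where $s$ is isotropic. It takes $[A_1\times A_2]$ to $\delta^![A_1\times A_2]$, which is $[A]$ because $A_2\to U$ is flat. So the left side of \eqref{eq-cover} is the descent of $e(E_{\bb R},s_+)\cap[A]$.

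\step{Step 2. Comparison with the algebraic class.}
We have
\[
e(E_{\bb R},s_+)\cap[A]=\sqrt e(E,s)\cap[A];
\]
compare \cite{OT2} and \cite[Lem.~5.1]{Sav}. Here is the argument. Both operations commute with proper pushforward. Passing to components and blowing up $Z(s)$, we may assume that either $s=0$, or $s$ is a section of an isotropic line subbundle $K$. In the first case the claim is $\sqrt e(E)=e(E_{\bb R})$ \cite{EG}. In the second, $E_{\bb R}\cong K\oplus(K^\perp/K)_{\bb R}$, so the left operation is $e(K,s)\sqrt e(K^\perp/K)$. So is the right one, by \cite[Prop.~1.1]{P21}.

Now $(A,E,s)$ is a Kuranishi chart of the exact fibration $R=\widetilde L_1\times_U\widetilde L_2$ over $U\times_BB_{12}$. Hence the left side of \eqref{eq-cover} is $[R]^\vir$.

\step{Step 3. A Lagrangian correspondence.}
The diagonal $C\to C\times_UC$ and the map \eqref{eq-lag} give
\[
R\longleftarrow L_{12}\times_MC\xrightarrow{\ j\ }L_{12}\times_BU.
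\]
The left map is an isomorphism on truncations, and $j$ is quasi-smooth. The form of $R$ is the loop $0=w-w\sim\lambda-\lambda\sim0$. Its first half is the difference of two copies of $\eta$, which is constant on the diagonal. Its second half is the form of $L_{12}$. So the correspondence is isotropic.

The two relative tangent complexes are the pullbacks of $\bb T_{C/U}[-1]$ and $\fib(\bb T_{C/U}\to\bb T_M)$. Their pairing is the one expressing that \eqref{eq-lag} is Lagrangian. Thus the correspondence is Lagrangian.

It respects orientations up to a sign depending only on ranks, which we compute on split data. Let $P_1,P_2,P_C\to Q$ describe $L_1$, $L_2$ and \eqref{eq-lag}. In K-theoretic notation, $R$ is oriented by $P_1+P_2+2P_C-2Q$. The correspondence induces the orientation in which one copy of $P_C$ is replaced by its dual. The sign is $(-1)^{\rk P_C}$, and $\rk P_C=(n-k)/2$ is even.

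By Theorem \ref{thm-park}(3), $[R]^\vir$ is $j^!$ of the smooth pullback of $[L_{12}]^\vir$. This is $p^*[L_{12}]^\vir$, proving \eqref{eq-cover}. For the last assertion, precompose with the unit $\bb Q_M\to f_{1*}\bb Q_{L_1}$.
\end{proof}

\section{Degeneration formula for logarithmic $\DT_4$-invariants}\label{sec-deg}
\subsection{The components and the logarithmic diagonal}\label{sec-diag}
Let $\Sigma$ be the cone complex of $\mc X$. Fix a smooth compactifiable model $\Upsilon\to T$ of vertical $1$-complexes. Both $\Sigma$ and $T$ have a height function to $\bb R_{\ge0}$, and the stack of expansions is $\Exp=\mc A_T\times_{[\bb A^1/\bb G_m]}\bb A^1$. Its central fibre is the divisor
\begin{equation}\label{eq-div}
\sum_\gamma m_\gamma\,\Exp_\gamma.
\end{equation}
Here $\gamma$ runs over the rays of $T$, and $m_\gamma$ is the height of the primitive generator $\rho$.

Fix $\gamma$, put $m=m_\gamma$, and let $\nu,e$ denote the vertices and edges of $\Gamma=\Upsilon_\rho$. Make the base change $t=t'^m$. On cone complexes it retains the lattice points of height divisible by $m$. Choose a smooth projective subdivision of $\Sigma$ in which the cones over the vertices and edges of $\Gamma$ are unions of cones.

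Let $Y_\nu$ be the divisor of the ray through $\nu$. It has multiplicity one in $\{t'=0\}$. With its toroidal boundary it is a log Calabi-Yau snc pair by adjunction, since our modifications are logarithmically \'etale. Its cone complex $\Sigma_\nu$ is the tangent cone at $\nu$ of the slice of height $m$.

An edge $e$ at $\nu$ gives a component $D_{\nu,e}$ of $\partial Y_\nu$. For the two ends of $e$, these are toroidal compactifications of the same torus bundle, and their cone complexes have the same support. So they have the same rank-zero expansions, with opposite volume forms. Let $M_e\to B_e=\mc A_{T_e}$ be a smooth model of their derived logarithmic Hilbert stack of $n_e$ points, where $n_e$ is the weight of $e$.

The data $\gamma(\nu)$ consist of the weight of $\nu$, the length $n_e$ on each $D_{\nu,e}$, and length zero on the rest of $\partial Y_\nu$. Curve classes on $Y_\nu$ are recorded by their images in $\mc X$. Take a smooth model $T_\nu$ for these data, refined so that it maps to $\prod_{e\ni\nu}T_e$.

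Choose a smooth refinement $T_{\partial\nu}$ of this product in which the image of each cone of $T_\nu$ is a union of cones, with lattices contained in the image lattices. Replace $T_\nu$ by its pullback. Then $T_\nu\to T_{\partial\nu}$ is combinatorially flat with reduced fibres, so the map of Artin fans $B_\nu\to B_{\partial\nu}$ is flat. The stack $B_\nu$ may be singular, but it is admissible, being finite over a fibre product of admissible stacks.

Let $M_\nu\to B_{\partial\nu}$ be the pullback of $\prod_{e\ni\nu}M_e$, with the form induced from $Y_\nu$. We have Lagrangians
\[
L_\nu=\dHilb_{\gamma(\nu)}(Y_\nu|\partial Y_\nu)\longrightarrow M_\nu\times_{B_{\partial\nu}}B_\nu.
\]
We write $[\mathsf r_{Y_\nu\to\partial Y_\nu}]^{\Lag}=[L_\nu]^{\Lag}$. By \S\ref{sec-rel}, it is the pushforward of the operator of any smooth refinement.

Finally, choose a smooth refinement $B_\Delta$ of $\prod_eB_e$ which maps to every $B_{\partial\nu}$. The \emph{logarithmic diagonal} $\Delta_\gamma$ is the pullback of $\prod_eM_e$ to $B_\Delta$. It is an oriented exact Lagrangian in $\prod_\nu\overline M_\nu$ over $B_\Delta$. The map $\Delta_\gamma\to\prod_\nu M_\nu$ is proper, because refinements are proper and each $M_e$ is separated. Let $\Delta_\gamma^{\Lag}$ be the pushforward of $[\Delta_\gamma]$.

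\subsection{Cutting the central fibre}
Put
\[
L^\square=\Delta_\gamma\times_{\prod M_\nu}\prod_\nu L_\nu,\qquad B^\square=B_\Delta\times_{\prod B_{\partial\nu}}\prod_\nu B_\nu.
\]
For a combinatorially flat map with reduced fibres, ordinary and logarithmic fibre products agree \cite[Prop.~1.7.3]{MR25}. So $B^\square$ is the Artin fan of the fibre product $T^\square$ of the cone complexes. The points of $T^\square$ are the \emph{matching} tuples $(\Gamma_\nu)\in\prod T_\nu$: for each $e$, the rays parallel to $e$ give the same weighted $0$-complex at both ends. Let $\dHilb_\gamma$ be the restriction of the family Hilbert stack to $\Exp_\gamma$.

\begin{prp}\label{prp-cut}
Replace $\Exp_\gamma$ and $B^\square$ by suitable open substacks containing the images of $\dHilb_\gamma$ and $L^\square$. Then there is an Artin fan $B_\gamma$ with proper morphisms
\[
\Exp_\gamma\longleftarrow B_\gamma\longrightarrow B^\square
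\]
of degrees $m_\gamma$ and $1$. The pullbacks of $\dHilb_\gamma$ and $L^\square$ to $B_\gamma$ are isomorphic as oriented exact symplectic fibrations.
\end{prp}
\begin{proof}
Let $T_\gamma$ be the tangent cone at $\rho$ of the slice of $T$ of height $m$. After the base change, the lattice of each cone containing $\rho$ is the direct sum of $\bb Z\rho$ and its part of height zero. So the divisor of $\rho$ in the base-changed stack of expansions is $\mc A_{T_\gamma}$. The map $\mc A_{T_\gamma}\to\Exp_\gamma$ is a finite homeomorphism. It is generically $\mathrm{pt}\to B\mu_m$, and so has degree $m$.

\step{Step 1. Cutting complexes.}
Let $x\in T_\gamma$ and let $\epsilon>0$ be small. The vertices of $\Upsilon_{\rho+\epsilon x}$ have the form $\nu+\epsilon y$, with $y\in\Sigma_\nu$ linear in $x$ on each cone. Its edges have constant directions. Each edge either joins two vertices near the same $\nu$, or tends to an edge of $\Gamma$ and is parallel to it. Magnifying by $1/\epsilon$ about each $\nu$, and letting $\epsilon\to0$, gives a matching tuple of weighted $1$-complexes $\Gamma_\nu(x)\subset\Sigma_\nu$.

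Conversely, given a matching tuple, place $\epsilon\Gamma_\nu$ at $\nu$ and join corresponding rays. This gives vertical complexes $\Gamma(\epsilon)$ tending to $\Gamma$. The two constructions are inverse up to tube vertices. As $T$ is a model, $T_\gamma$ therefore embeds piecewise linearly in the set of all matching tuples. So does $T^\square$.

\step{Step 2. Cutting expansions.}
Consider any family of vertical complexes near $\Gamma$, with tangent cone $T'$ in place of $T_\gamma$. The ray through $(\nu,\rho)$ corresponds to the stratum $Y_\nu\times\mc A_{T'}$, and its star in the family of complexes is the family $\Gamma_\nu(x)$. In a toroidal modification, the normalized closure of the stratum of a ray is the modification given by its star.

Refine $T'$ and insert tube vertices where the complexes cross walls of $\Sigma_\nu$. Then the piece $\mf Y_\nu$ becomes the expansion of $Y_\nu$ along $\Gamma_\nu(x)$. Likewise, the double locus of $e$ is the expansion of $D_{\nu,e}$ along the common $0$-complex. These identifications respect the gluing maps, since they do so over the dense point of $\mc A_{T'}$.

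Tubes are detected by weights. So a stable subscheme of the glued expansion is the same as a tuple of stable subschemes of the pieces with equal boundary restrictions.

\step{Step 3. The occupied cones.}
Call a cone of $T_\gamma$ or $T^\square$ \emph{occupied} if its point in the Artin fan carries a point of the pullback of $\dHilb_\gamma$, respectively of $L^\square$. We claim that the interiors of the occupied cones form the same set of matching tuples on both sides.

If $x$ is interior to an occupied cone of $T_\gamma$, then Step 2 gives matching stable subschemes on the expansions of the $\Gamma_\nu(x)$. As the $T_\nu$ are models, the tuple is interior to an occupied cone of $T^\square$.

Conversely, take a tuple interior to an occupied cone of $T^\square$, and apply Step 2 to the family of glued complexes over that cone. Each $\Gamma(\epsilon)$ carries a stable subscheme, so it is a point of $T$. As $T$ is finite, this piecewise linear path lies in one cone for small $\epsilon$. Its limit has fibre $\Gamma$ up to tubes, and so equals $\rho$. Thus the tuple lies in $T_\gamma$, in the interior of an occupied cone. This proves the claim.

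\step{Step 4. Conclusion.}
The occupied cones generate subcomplexes of $T_\gamma$ and $T^\square$ with the same support. They define the required open substacks. Let $B_\gamma$ be the Artin fan of a sufficiently fine common refinement. Its morphisms have the stated degrees.

Over $B_\gamma$, the family $\mf Y_\nu$ and the universal expansion of $Y_\nu$ differ by insertions of tubes, by Step 2. By Theorem \ref{thm-or}, they have the same oriented exact Lagrangian. By Theorems \ref{thm-liu}(2) and \ref{thm-or}, the pullback of $\dHilb_\gamma$ is the intersection of the product of these Lagrangians with the diagonal. This intersection is the pullback of $L^\square$.
\end{proof}

\subsection{Proof of the degeneration formula}\label{sec-proof}
\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-or}, the family Hilbert stack has a virtual class in Chow groups, the square-root pullback of $[\Exp]$. Bivariance gives part (1). With \eqref{eq-div}, it also gives
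\[
i_0^![\Hilb_{\beta,\chi}(\mc X/\bb A^1)]^\vir=\sum_\gamma m_\gamma[\dHilb_\gamma]^\vir,
\]
where each term is pushed forward to the central fibre.

Let $\mathsf H_\gamma$ be the common pullback in Proposition \ref{prp-cut}. Square-root pullbacks commute with proper pushforward. So $[\mathsf H_\gamma]^\vir$ pushes forward to $m_\gamma[\dHilb_\gamma]^\vir$ on one side, which proves \eqref{eq-dec}. On the other side it pushes forward to $[L^\square]^\vir$.

Apply Theorem \ref{thm-glue} to $M=\prod M_\nu$ over $\prod B_{\partial\nu}$. Take $L_1=\Delta_\gamma$ over $B_\Delta$, and $L_2=\prod L_\nu$ over $\prod B_\nu$, which is flat over $\prod B_{\partial\nu}$. We obtain
\[
b_{\gamma*}[\mathsf H_\gamma]^\vir=\Big[\prod_\nu L_\nu\Big]^{\Lag}(\Delta_\gamma^{\Lag}).
\]
Now \eqref{eq-split} follows from \eqref{eq-kun}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-num}]
The family Hilbert stack is proper over the base, so the integral may be computed on the central fibre. The relative fundamental class of a glued expansion is the sum of those of its pieces. The complex $\OO_{\mf Z}$ restricts to the universal sheaves of the pieces, and is preserved by pullback along tube contractions. So $\mathrm{ch}_k(\alpha)$ is additive over the vertices, and $a_\gamma^*\xi=b_\gamma^*(\boxtimes_\nu\xi)$. Apply the projection formula to \eqref{eq-dec} and \eqref{eq-split}.
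\end{proof}

\end{document}
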